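# The Arkhipov–Bezrukavnikov equivalence for integral motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify Iwahori–Whittaker Tate motives on the affine flag variety, over $\operatorname{Spec}\mathbf Z$ and with $\mathbf Z$-coefficients, with ind-coherent sheaves on a motivic form of the Springer resolution of the dual group. No prime is excluded. This motivic form is built from non-split mixed Tate motives: its Betti realization resolves the unipotent variety, while its reduction resolves the nilpotent cone. We deduce that Iwahori–Whittaker motives can be recovered from reduced motives if and only if the primes below the Coxeter number are inverted.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The motivic Springer resolution. 4. Wakimoto and Whittaker motives. 5. Construction of the functor. 6. Simple reflections. 7. The equivalence. 8. Comparison with reduced motives.

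## 1. Introduction

Let $G$ be a split reductive group with dual group $\hat G$. The Iwahori-fixed vectors in the compactly supported Whittaker model of $G(\mathbf F_q(\!(t)\!))$ form the antispherical module of the Iwahori–Hecke algebra. Its generic version is the Grothendieck group of $\hat G\times\mathbf G_m$-equivariant coherent sheaves on the Springer resolution $\tilde{\mathcal N}=\hat G\times^{\hat B}\hat{\mathfrak u}$. Arkhipov and Bezrukavnikov [AB] lifted this to an equivalence for Iwahori–Whittaker sheaves on the affine flag variety,
$$D^b_{\mathcal{IW}}(\mathrm{Fl},\overline{\mathbf Q}_\ell)\cong D^b\mathrm{Coh}(\tilde{\mathcal N}/\hat G)=D^b\mathrm{Coh}(\hat{\mathfrak u}/\hat B).\tag{1.1}$$
Bezrukavnikov's description of the affine Hecke category [Be] is built on it.

The equivalence (1.1) depends on $\ell$, and it sees neither weights nor torsion. With the aim of lifting it to motivic sheaves, Cass, van den Hove and Scholbach constructed an integral motivic Satake equivalence [CHS1], and then central and Wakimoto motives [CHS2]. In [CHS3] they treat Whittaker motives on the affine Grassmannian, and announce a motivic version of (1.1) as future work.

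In this paper we prove a motivic version of (1.1) over $\operatorname{Spec}\mathbf Z$ with integral coefficients. The obvious candidate for the dual side is
$$\mathrm{IndCoh}(\hat{\mathfrak u}/\hat B\times\mathbf G_m)\otimes_{D(\mathrm{Ab}^{\mathbf Z})}\mathrm{DTM}(\operatorname{Spec}\mathbf Z),\tag{1.2}$$
where $\mathrm{Ab}^{\mathbf Z}$ denotes graded abelian groups and $\mathrm{DTM}$ denotes Tate motives. This candidate is wrong whenever $\hat{\mathfrak u}$ is non-abelian. The Springer resolution itself has to be replaced by a motive.

### 1.1. The motivic Springer resolution

Let $\hat U$ be the unipotent radical of $\hat B$. The logarithm identifies $\mathbf Q[\hat U]$ with the graded algebra $\operatorname{Sym}\hat{\mathfrak u}^*_{\mathbf Q}$. The lattice $\mathbf Z[\hat U]$ is usually not graded. It is, however, stable under the power maps $u\mapsto u^a$, which act by $a^n$ in degree $n$. We show that such lattices are the Betti realizations of the rationally split iterated extensions of the $\mathbf Z(n)$, cf. Proposition 3.2 and §3.2.

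**Theorem 1.1.** *There is a $\hat B$-equivariant commutative algebra $R$ in $\mathrm{DTM}(\operatorname{Spec}\mathbf Z)$ with Betti realization $\mathbf Z[\hat U]$. Its rationalization, and its reduction in the sense of [ES], are the symmetric algebras on $\hat{\mathfrak u}^*_{\mathbf Q}(1)$ and $\hat{\mathfrak u}^*(1)$, respectively.*

For example, if $G=\mathrm{GL}_3$ and $u=\exp(n)$, then $u_{31}=n_{31}+\frac12n_{32}n_{21}$. The functions $u_{31}$ and $u_{32}u_{21}$ span an extension of $\mathbf Z(1)$ by $\mathbf Z(2)$ inside $R$. It does not split, so its class is $-1\in\mathbf Z^\times$.

We write $\mathrm{IndCoh}(\hat U^{\rm mot}/\hat B)$ for the category of $\hat B$-equivariant $R$-modules, cf. Definition 3.4.

### 1.2. The equivalence

Let $\mathrm{Whit}(\mathrm{Fl})$ be the category of Iwahori–Whittaker Tate motives over $\operatorname{Spec}\mathbf Z$, and let $\delta^\psi$ be its basic object (Definition 4.3). Our main result is the following, cf. Theorem 7.1 and Remark 7.3.

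**Theorem 1.2.** *For every split reductive group $G$ there is a $\mathrm{DTM}(\operatorname{Spec}\mathbf Z)$-linear equivalence of stable $\infty$-categories*
$$\Phi:\mathrm{IndCoh}(\hat U^{\rm mot}/\hat B)\xrightarrow{\ \sim\ }\mathrm{Whit}(\mathrm{Fl}).$$
*Under Assumption 2.3, to which the general case reduces, it sends $R$ to $\delta^\psi$. It turns tensor products with representations of $\hat G$ and characters of $\hat B$ into convolution with central motives and Wakimoto motives, respectively.*

The statement over other base schemes follows by base change. Betti realization yields an equivalence with sheaves on $\hat U/\hat B$ over $\mathbf Z$. Reduction yields a mixed equivalence with sheaves on $\hat{\mathfrak u}/\hat B\times\mathbf G_m$ over $\mathbf Z$ (Corollary 7.2).

### 1.3. Reduced motives and the Coxeter number

Eberhardt and Scholbach [ES, §1.6.1] raised the question of recovering motives from reduced motives by a tensor product as in (1.2). By [CHS3], this is possible for Whittaker motives on the affine Grassmannian. On the affine flag variety we obtain a sharp answer, cf. Theorem 8.1. Let $h$ be the largest Coxeter number of a simple factor of $G$.

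**Theorem 1.3.** *Let $\Lambda\subset\mathbf Q$ be a subring. If all primes $p<h$ are invertible in $\Lambda$, then $\mathrm{Whit}(\mathrm{Fl})$ and (1.2) are equivalent with $\Lambda$-coefficients. Otherwise $\mathrm{Whit}(\mathrm{Fl})\otimes\Lambda$ is not the base change of any $D(\mathrm{Ab}^{\mathbf Z})$-linear category, and neither is the category of stratified Tate motives on $\mathrm{Fl}$ with $\Lambda$-coefficients.*

### 1.4. Methods and related work

The construction of $\Phi$ from highest weight arrows and monodromy follows [AB], see also [AR, BRR]. To make it integral, we show that a rational morphism between Wakimoto-filtered motives is integral as soon as its Betti realization is. This fact and Theorem 1.1 rest on the Beilinson–Lichtenbaum theorem, in the manner of Positselski's description of Tate motives with finite coefficients [Po].

Our proof of full faithfulness differs from those in [AB] and [BRR]. They use the regular quotient of the Hecke category and the tilting property of averaged central sheaves, and [BRR] excludes small characteristics. For Betti sheaves over $\mathbf Z$, the functor was constructed by Dhillon–Taylor [DT], and the tilting property was proved by Taylor [Ta]. We use neither of these two tools. Instead we test $\Phi$ against a single skyscraper sheaf at $1\in\hat U$. This can be done one simple root at a time, and comes down to the Picard–Lefschetz formula for a nodal conic. The general case follows because $\hat T$ contracts $\hat U$.

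We do not treat the monoidal equivalence of [Be].

## 2. Preliminaries

### 2.1. Tate motives

We use Spitzweck's category $\mathrm{DM}$ [Sp], extended to prestacks as in [CHS2, §2.2]. Put $\mathcal T=\mathrm{DTM}(\operatorname{Spec}\mathbf Z)$, and let $\Gamma(E)$ be the mapping complex from $\mathbf Z$ to $E\in\mathcal T$. Betti realization is denoted by $\beta$, and we identify $\beta\mathbf Z(1)$ with $\mathbf Z$.

In a compactly generated $\mathcal T$-linear category there are objects $\underline{\mathrm{Hom}}(X,Y)\in\mathcal T$ with
$$\Gamma(\underline{\mathrm{Hom}}(X,Y)(n))=\mathrm{Maps}(X,Y(n)).$$
Since $\mathcal T$ is rigid, for compact $X$ they commute with colimits in $Y$ and with base change in $\mathcal T$. We write $\langle X_i\rangle$ for the localizing subcategory generated by the Tate twists of the $X_i$. We write $X\approx Y$ if $X\cong Y(n)$ for some $n$.

**Lemma 2.1.**

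1. *$\Gamma(\mathbf Z(n))$ is zero for $n<0$, equals $\mathbf Z$ for $n=0$, and lies in degrees $\ge1$ for $n>0$.*
2. *For $m,n\ge1$, the cofiber of $\Gamma(\mathbf Z/m(n))\to R\Gamma(\mathrm{Gal}_{\mathbf Q},\mu_m^{\otimes n})$ lies in degrees $\ge1$.*

*Proof.* For $n\le0$ see [Sp]. For $n\geq1$ we use the localization sequence
$$\bigoplus_pR\Gamma(\mathbf F_p,\mathbf Z(n-1))[-2]\to\Gamma(\mathbf Z(n))\to R\Gamma(\mathbf Q,\mathbf Z(n)).$$
The complex $R\Gamma(\mathbf F_p,\mathbf Z(j))$ is $\mathbf Z$ for $j=0$, and $\mathbf Z/(p^j-1)[-1]$ for $j>0$. Hence the first term lies in degrees $\ge2$, also modulo $m$.

By the Beilinson–Lichtenbaum theorem [Vo], $R\Gamma(\mathbf Q,\mathbf Z/m(n))=\tau^{\le n}R\Gamma(\mathrm{Gal}_{\mathbf Q},\mu_m^{\otimes n})$. This gives (2). Part (1) holds rationally by Borel's theorem. It then holds integrally, because $\Gamma(\mathbf Q/\mathbf Z(n))$ lies in degrees $\ge0$ by (2). ∎

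Let $\mathcal T^+\subset\mathcal T$ be the closure of the objects $\mathbf Z(n)[-i]$, for $n\in\mathbf Z$ and $i\ge0$, under extensions and filtered colimits.

**Lemma 2.2.** *For $E\in\mathcal T^+$, the complexes $\Gamma(E)$ and $\beta E$ lie in degrees $\ge0$ and have torsion-free $H^0$. The map $H^0\Gamma(E)\to H^0\beta E$ is injective, and*
$$H^0\Gamma(E)=H^0\Gamma(E)_{\mathbf Q}\cap H^0\beta E.$$

*Proof.* Let $A$ be $\mathbf Z$, $\mathbf Q$ or $\mathbf Q/\mathbf Z$. Then $\Gamma(E)\otimes A$ and $\beta E\otimes A$ lie in degrees $\ge0$, and the fiber of the map between them lies in degrees $\ge1$. This holds for the generators by Lemma 2.1, and it is preserved by extensions and filtered colimits. Thus the exact sequence
$$0\to H^0\Gamma(E)\to H^0\Gamma(E)_{\mathbf Q}\to H^0(\Gamma(E)\otimes\mathbf Q/\mathbf Z)$$
injects termwise into its analogue for $\beta E$. All claims follow. ∎

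### 2.2. Group-theoretic notation

Fix a pinning of $G$, with $T\subset B$, and let $\mathcal I\subset L^+G$ be the preimage of $B$. Then $\mathrm{Fl}=LG/\mathcal I$ is stratified by $\mathcal I$-orbits $\mathrm{Fl}^w$, indexed by $W=X_*(T)\rtimes W_0$. Translations are written $t(\lambda)$. For dominant $\lambda$, the element $t(\lambda)$ has length $\langle2\rho,\lambda\rangle$ and is minimal in $t(\lambda)W_0$. We write $\mu\preceq\lambda$ if $\lambda-\mu$ is a sum of positive coroots.

**Assumption 2.3.** There are $\zeta\in X_*(T)$ and $\theta\in X^*(T)$ with $\langle\alpha,\zeta\rangle=\langle\theta,\alpha^\vee\rangle=1$ for all simple roots $\alpha$. We fix such elements.

This holds for $\mathrm{GL}_n$, and for $(G_{\rm sc}\times T_{\rm sc})/Z(G_{\rm sc})$ in every type. We remove it in Remark 7.3.

The dual group $\hat G$ is taken over $\mathbf Z$, and $\hat B=\hat T\hat U$ is its *negative* Borel subgroup. For dominant $\lambda$, the induced module $H^0(\lambda)$ comes with a $\hat B$-linear map $\mathrm{ev}_\lambda:H^0(\lambda)\to\mathbf Z_\lambda$ onto its highest weight space [Ja].

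For a smooth affine $\mathbf Z$-group $H$, let $\mathrm{Rep}\,H$ be the exact category of representations on finite free $\mathbf Z$-modules. Put
$$\mathcal R_H=\mathrm{Ind}(D^b\mathrm{Rep}\,H)\otimes_{D(\mathbf Z)}\mathcal T.$$

### 2.3. The Hecke category and the central functor

Let $\Delta_w,\nabla_w\in\mathrm{DM}(\mathcal I\backslash\mathrm{Fl})$ be the $!$- and $*$-extensions of $\mathbf Z_{\mathrm{Fl}^w}[l(w)]$, and let $\delta=\Delta_e$. Let $\mathcal H$ be the ind-completion of the thick subcategory generated by the $\Delta_w(n)$. It is a $\mathcal T$-linear monoidal $\infty$-category under convolution [CHS2, §2.2.8, Proposition 4.17].

By [CHS2, Proposition 5.3], we have $\Delta_v\star\Delta_w\cong\Delta_{vw}$ and $\nabla_v\star\nabla_w\cong\nabla_{vw}$ if the lengths add. Moreover $\Delta_w$ is invertible, with $\Delta_w^{-1}\approx\nabla_{w^{-1}}$. For a simple reflection $s$, put $B_s=\mathbf Z_{\mathrm{Fl}^{\le s}}[1]$. There are fiber sequences
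$$\delta\xrightarrow{\ \iota\ }\Delta_s\to B_s,\qquad\delta(-1)[-1]\to B_s\to\nabla_s.\tag{2.1}$$
Adjunction and homotopy invariance give
$$\underline{\mathrm{Hom}}(\Delta_v,\nabla_w)=\begin{cases}\underline{\mathrm{End}}(\delta)=\bigoplus_{i\ge0}\operatorname{Sym}^i(X^*(T))(-i)[-2i]&v=w,\\0&v\ne w.\end{cases}\tag{2.2}$$
The same formula holds for Betti sheaves. Hence $\beta\underline{\mathrm{Hom}}(X,Y)=R\mathrm{Hom}(\beta X,\beta Y)$ for all compact $X,Y\in\mathcal H$.

The Wakimoto motives $J_\lambda$, for $\lambda\in X_*(T)$, satisfy $J_\lambda\star J_\mu\approx J_{\lambda+\mu}$, and $J_\lambda\approx\nabla_{t(\lambda)}$ for dominant $\lambda$. We will normalize their twists in §5.1. By [CHS2, Lemma 5.10],
$$\underline{\mathrm{Hom}}(J_\lambda,J_\mu)=0\quad\text{unless }\mu\preceq\lambda.\tag{2.3}$$

In the motivic Satake equivalence [CHS1], the group $\hat G$ is graded by Tate twists. The grading is induced by conjugation with the cocharacter $\pm\theta$ of $\hat T$. Twisting $V_\lambda$ by $\pm\langle\theta,\lambda\rangle$ therefore gives an exact symmetric monoidal functor $\mathrm{Rep}\,\hat G\to\mathrm{MTM}(L^+G\backslash\mathrm{Gr})$. The objects in its image have free constant terms, so their exterior and convolution products are mixed Tate.

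Let $\mathsf Z:\mathrm{Rep}\,\hat G\to\mathcal H$ be the composite with the central functor of [CHS2]. We use the following results of that paper.

- **(Z1)** The functor $\mathsf Z$ sends short exact sequences to fiber sequences. The object $\mathsf Z(V)$ has a functorial finite filtration with graded pieces $\approx V_\lambda\otimes J_\lambda$, in which the lower weights come first (Theorem 5.24).
- **(Z2)** At the level of homotopy categories, $\mathsf Z$ is a monoidal functor to the Drinfeld center of $\mathcal H$. For $Y=\mathsf Z(V')$, the half-braiding $\sigma_{V,Y}:\mathsf Z(V)\star Y\to Y\star\mathsf Z(V)$ is the image of the symmetry of $V\otimes V'$ (Theorems 4.38, 4.41, 4.49 and Proposition 4.47). Here we have multiplied $\sigma$ by the sign, given by the parity of components, that also modifies the commutativity constraint in the Satake equivalence.
- **(Z3)** There are monodromy maps $N_V:\mathsf Z(V)(1)_{\mathbf Q}\to\mathsf Z(V)_{\mathbf Q}$. They are natural in $V$ and satisfy $N_{V\otimes V'}=N_V\star1+1\star N_{V'}$ (Theorems 3.2 and 4.41).
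- **(Z4)** The sheaf $\beta\mathsf Z(V)$ is given by the usual unipotent nearby cycles (§3.8). These commute with hyperbolic localization, compatibly with monodromy (Proposition 3.17).

Let $m_V$ be the monodromy automorphism of $\beta\mathsf Z(V)$, which is defined integrally. By construction, $N$ comes from a non-zero tensor derivation of the fiber functor at $1$ on $\mathrm{DTM}(\mathbf G_m,\mathbf Q)$. On unipotent local systems over $\mathbf C^\times$, every such derivation is a multiple of the logarithm of the monodromy. After rescaling $N$ by a non-zero rational number, we may therefore assume
$$m_V=\exp(\beta N_V).\tag{2.4}$$

## 3. The motivic Springer resolution

### 3.1. Adams lattices

**Definition 3.1.** An *Adams lattice* is a finite free $\mathbf Z$-module $L$ with a grading $L_{\mathbf Q}=\bigoplus_nL^n_{\mathbf Q}$, subject to the following condition. For every prime $p$ and every $a\in\mathbf Z_p^\times$, the operator $\Psi^a$ acting by $a^n$ in degree $n$ preserves $L\otimes\mathbf Z_p$. Morphisms are additive maps preserving the rational gradings.

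We filter $L$ by the submodules $L\cap L^{\ge n}_{\mathbf Q}$, and write $\operatorname{gr}L$ for the associated graded.

Let $\mathcal E\subset\mathcal T$ consist of those iterated extensions of the $\mathbf Z(n)$ whose rationalization is a direct sum of objects $\mathbf Q(n)$.

**Proposition 3.2.** *Betti realization is a symmetric monoidal equivalence from $\mathcal E$ to the category of Adams lattices. Let $L\mapsto L^{\rm mot}$ be its inverse. Then $L^{\rm mot}$ has a functorial filtration with graded pieces $(\operatorname{gr}^nL)(n)$. A short exact sequence of Adams lattices that stays exact on $\operatorname{gr}$ yields a fiber sequence.*

*Proof.* For $E\in\mathcal E$, the decomposition of $E_{\mathbf Q}$ grades $\beta E_{\mathbf Q}$. By comparison with the étale realization, $\mathrm{Gal}_{\mathbf Q}$ acts on $\beta E\otimes\mathbf Z_p$. An element $\gamma$ acts by $\Psi^{\chi(\gamma)}$, where $\chi$ is the cyclotomic character. Since $\chi$ is surjective, $\beta E$ is an Adams lattice.

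For $E,E'\in\mathcal E$ we have $\underline{\mathrm{Hom}}(E,E')\in\mathcal T^+$, and rational morphisms are the same as graded maps. By Lemma 2.2, mapping spaces in $\mathcal E$ are discrete and $\beta$ is fully faithful.

We prove essential surjectivity by induction on the number of degrees. Let $n$ be the top degree of $L$, and put $L_n=L\cap L^n_{\mathbf Q}$. The quotient $L'=L/L_n$ is an Adams lattice, so $L'=\beta E'$ by induction. For some $m$, there is a homomorphism $\phi:L'\to m^{-1}L_n/L_n$ with
$$L=\{(a,b)\in L'\oplus m^{-1}L_n:\ \phi(a)=b\bmod L_n\}.$$
The stability of $L$ under the $\Psi^a$ says that $\phi$ is Galois equivariant.

The motive $E'$ is an iterated extension of objects $\mathbf Z(k)$ with $k<n$. Lemma 2.1(2) and dévissage thus give
$$\mathrm{Hom}(E',\mathbf Z/m(n))=\mathrm{Hom}_{\mathrm{Gal}_{\mathbf Q}}(L',\mu_m^{\otimes n}).$$
So $\phi$ lifts to a map $E'\to(m^{-1}L_n/L_n)(n)$. Its fiber product with $(m^{-1}L_n)(n)$ is a rationally split extension of $E'$ by $L_n(n)$, with realization $L$.

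This induction also produces the filtration. It is functorial because $\mathrm{Maps}(\mathbf Z(a),\mathbf Z(b))=0$ for $a>b$. The last claim can be checked on graded pieces. ∎

**Corollary 3.3.** *For a smooth affine $\mathbf Z$-group $H$, the construction $L\mapsto L^{\rm mot}$ lifts to a symmetric monoidal functor from $H$-equivariant Adams lattices to compact objects of $\mathcal R_H$, with the same exactness property.*

*Proof.* The coaction $L\to\mathbf Z[H]\otimes L$ is a morphism of ind-Adams lattices. It makes $L^{\rm mot}$ a $\mathbf Z[H]$-comodule in the ordinary category $\mathrm{Ind}\,\mathcal E$, and hence in $\mathcal T$.

The compact objects of $\mathcal R_H$ embed fully faithfully into comodules in $\mathcal T$. Indeed, as $\Gamma(\mathbf Z(n))$ is bounded below, the mapping complex from $M$ to $M'(n)$ is $R\mathrm{Hom}_H(M,M')\otimes\Gamma(\mathbf Z(n))$ in both categories. The comodule $L^{\rm mot}$ lies in the image, since it is an iterated extension of the $(\operatorname{gr}^nL)(n)$. ∎

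### 3.2. The dual category

Let $\hat B$ act on $\hat U$ by conjugation, and grade $\mathbf Q[\hat U]=\operatorname{Sym}\hat{\mathfrak u}^*_{\mathbf Q}$ by degree. For an integer $a$, the operator $\Psi^a$ is pullback along $u\mapsto u^a$, so it preserves $\mathbf Z[\hat U]$.

The $\hat T$-weights of $\mathbf Z[\hat U]$ are $\succeq0$. The weight spaces of height $\le d$ span a $\hat B$-stable submodule of finite rank. It is an Adams lattice, because the integers prime to $p$ are dense in $\mathbf Z_p^\times$. Passing to the colimit over $d$, Corollary 3.3 gives a commutative algebra in $\mathcal R_{\hat B}$.

**Definition 3.4.** We put $R=\mathbf Z[\hat U]^{\rm mot}$ and
$$\mathcal S=\mathrm{IndCoh}(\hat U^{\rm mot}/\hat B):=\mathrm{Mod}_R(\mathcal R_{\hat B}),\qquad\mathcal O(\lambda):=R\otimes\mathbf Z_\lambda.$$

The Tate twists of the $\mathcal O(\lambda)$ are compact generators of $\mathcal S$. The powers of the augmentation ideal of $\mathbf Z[\hat U]$ are saturated, so they form the filtration of §3.1. Thus $\operatorname{gr}\mathbf Z[\hat U]=\operatorname{Sym}\hat{\mathfrak u}^*$. Since the reduction of $L^{\rm mot}$ is $\operatorname{gr}L$, this proves Theorem 1.1.

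Let $\mathfrak m$ be the fiber of the augmentation $R\to\mathbf Z$. Its weights are $\succ0$, so the bar resolution shows
$$\mathfrak m\in\langle\mathcal O(\nu):\nu\succ0\rangle.\tag{3.1}$$

**Lemma 3.5.** *We have $\underline{\mathrm{Hom}}(\mathcal O(\lambda),\mathcal O(\mu))=0$ unless $\mu\preceq\lambda$, and $\underline{\mathrm{End}}(\mathcal O(\lambda))=\mathbf Z$.*

*Proof.* Taking $\hat T$-invariants in the normalized cochain complex of $\hat U$ shows that $H^*(\hat B,\mathbf Z_\nu)=0$ unless $\nu\preceq0$, and that $H^*(\hat B,\mathbf Z)=\mathbf Z$. Apply this to $R\otimes\mathbf Z_{\mu-\lambda}$, using that $\mathfrak m$ has weights $\succ0$. ∎

## 4. Wakimoto and Whittaker motives

### 4.1. Wakimoto-filtered motives

Let $\mathrm{Wak}\subset\mathcal H$ be the closure of the $J_\lambda(n)$ under extensions. It is a full monoidal subcategory, and it contains the $\mathsf Z(V)$.

**Proposition 4.1.** *For $X,Y\in\mathrm{Wak}$ we have $\underline{\mathrm{Hom}}(X,Y)\in\mathcal T^+$. Hence $\mathrm{Wak}$ is an ordinary category, and $\beta$ is faithful on it. Its Hom groups and their Betti analogues are torsion-free. A rational morphism is integral if and only if its Betti realization is.*

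*Proof.* By Lemma 2.2 it suffices to prove the first claim. After dévissage and convolution with a very dominant $J_\nu$, we may assume $X=\nabla_v$ and $Y=\nabla_w$.

We induct on $l(v)$. The case $l(v)=0$ is (2.2). If $vs<v$, then
$$\underline{\mathrm{Hom}}(\nabla_v,\nabla_w)\approx\underline{\mathrm{Hom}}(\nabla_{vs},\nabla_w\star\Delta_s).$$
For $ws<w$ we have $\nabla_w\star\Delta_s\approx\nabla_{ws}$. For $ws>w$, (2.1) shows that $\nabla_w\star\Delta_s$ is an iterated extension of $\nabla_w$, $\nabla_w(-1)[-1]$ and $\nabla_{ws}$. ∎

In particular, $\mathsf Z$ is a monoidal functor of $\infty$-categories. More generally, constructions within $\mathrm{Ind}\,\mathrm{Wak}\subset\mathcal H$ need no higher coherences.

The next lemma is well known for sheaves, cf. [AB, AR].

**Lemma 4.2.** *Let $w=u\,t(\lambda)$ with $u\in W_0$. Then $\Delta_u\star J_\lambda\approx\Delta_w$ modulo $\langle\Delta_y:y<w\rangle$. In particular, $J_\lambda$ is supported on $\mathrm{Fl}^{\le t(\lambda)}$.*

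*Proof.* Let $\nu$ be very dominant, and put $v=u\,t(-\nu)$ and $v'=t(-\nu-\lambda)$. Then $\Delta_u\star J_\lambda\approx\Delta_v\star\Delta_{v'}^{-1}$, and $v=wv'$.

Choose a reduced expression $w=s_1\cdots s_k\omega$ with $l(\omega)=0$. Put $v_0=v$ and $v_i=s_iv_{i-1}$, so that $v_k=\omega v'$. Each $\Delta_{v_{i-1}}\star\Delta_{v_i}^{-1}$ is $\Delta_{s_i}^{\pm1}$. Therefore
$$\Delta_v\star\Delta_{v'}^{-1}\cong\Delta_{s_1}^{\pm1}\star\dots\star\Delta_{s_k}^{\pm1}\star\Delta_\omega.$$
By (2.1), $\Delta_s^{-1}\approx\Delta_s$ modulo $\langle\delta\rangle$. Products over proper subwords lie in $\langle\Delta_y:y<w\rangle$. ∎

### 4.2. Whittaker motives

There is no Artin–Schreier sheaf over $\mathbf Z$, so we use the Kirillov model of [GL], as is done in [CHS3] and [Sa].

Let $U^-\subset G/B\subset\mathrm{Fl}$ be the big cell through the base point. Let $\psi:U^-\to\mathbf G_a$ be the sum of the simple root coordinates. Let $z\in\mathbf G_m$ act on $\mathbf A^1$ by scaling and on $\mathrm{Fl}$ by $\zeta(z)^{-1}$. We have equivariant maps
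$$\mathbf G_m\xrightarrow{\ k\ }\mathbf A^1\xleftarrow{\ a\ }\mathbf A^1\times U^-\xrightarrow{\ j\ }\mathbf A^1\times\mathrm{Fl},\qquad a(y,u)=y-\psi(u).$$
The category $\mathrm{DM}(\mathcal I\backslash\mathrm{Fl})$ acts on $\mathrm{DM}(\mathbf G_m\backslash(\mathbf A^1\times\mathrm{Fl}))$ by convolution on the right.

**Definition 4.3.** Put $\delta^\psi=j_!a^*k_*\mathbf Z[\dim U^-+1]$. We define $\mathrm{Whit}(\mathrm{Fl})$ as the ind-completion of the thick subcategory generated by the $\delta^\psi\star\Delta_w(n)$. It is a right $\mathcal H$-module.

Let $\mathcal U^-\subset L^+G$ be the preimage of $U^-$. If $w$ is minimal in $W_0w$, then $\delta^\psi\star\Delta_w$ is obtained by the recipe defining $\delta^\psi$, applied to the $\mathcal U^-$-orbit of $w$. These are the usual standard Iwahori–Whittaker objects. They generate $\mathrm{Whit}(\mathrm{Fl})$ by part (2) of the next lemma.

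**Lemma 4.4.**

1. *$\underline{\mathrm{End}}(\delta^\psi)=\mathbf Z$.*
2. *$\delta^\psi\star B_s=0$ for simple reflections $s\in W_0$. Hence $\delta^\psi\star\Delta_u\cong\delta^\psi$ for $u\in W_0$.*
3. *If $Y,Y'$ are compact and $Y\star B_s=0$, then $\underline{\mathrm{Hom}}(Y,Y'\star B_s)=0$.*
4. *$\underline{\mathrm{Hom}}(\delta^\psi\star\Delta_v,\delta^\psi\star\nabla_w)$ vanishes if $W_0v\ne W_0w$. It equals $\mathbf Z$ if $v=w$ is minimal in $W_0w$.*
5. *$\underline{\mathrm{Hom}}(\delta^\psi\star J_\lambda,\delta^\psi\star J_\mu)=0$ unless $\mu\preceq\lambda$, and it equals $\mathbf Z$ for $\mu=\lambda$.*
6. *$\mathrm{Whit}(\mathrm{Fl})=\langle\delta^\psi\star J_\lambda:\lambda\in X_*(T)\rangle$.*

*Proof.* (1) The functors $j_!$, $a^*$ and $k_*$ are fully faithful, and $\mathbf G_m\backslash\mathbf G_m=\operatorname{Spec}\mathbf Z$.

(2) Let $\pi_s$ be the $\mathbf P^1$-fibration of $\mathrm{Fl}$ attached to $s$, so that $Y\star B_s\cong\pi_s^*\pi_{s!}Y[1]$. The restriction of $\pi_s$ to $U^-$ is a trivial $\mathbf A^1$-bundle, with $\psi$ as a fiber coordinate. So $\pi_{s!}\delta^\psi$ is computed by the $!$-pushforward of $k_*\mathbf Z$ from $\mathbf A^1$ to the point. This vanishes by the sequence $0_*\mathbf Z(-1)[-2]\to\mathbf Z\to k_*\mathbf Z$. The second claim follows from (2.1).

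(3) As $\pi_s^*$ is conservative, $\pi_{s!}Y=0$. Now use that $\pi_s^*$ and $\pi_s^!$ agree up to twist and shift.

(4) Up to twist, the object in question is $\underline{\mathrm{Hom}}(\delta^\psi\star\Delta_v\star\Delta_{w^{-1}},\delta^\psi)$. The target is supported over the closed subscheme $G/B$. The source is a $!$-pushforward along a map with image in $L^+G\,v\,\mathcal I\,w^{-1}\mathcal I/\mathcal I$. This set misses $G/B$ unless $W_0v=W_0w$.

Now let $w$ be minimal. The cofiber of $\Delta_w\to\nabla_w$ lies in $\langle\Delta_y:y<w\rangle$, and no such $y$ is in $W_0w$. So the object equals $\underline{\mathrm{End}}(\delta^\psi\star\nabla_w)$, which is $\mathbf Z$ by (1).

(5) We may assume that $\lambda$ and $\mu$ are dominant. By (4), non-vanishing requires some $v\le t(\lambda)$ in $W_0t(\mu)$. Projecting to $\mathrm{Gr}$ gives $\mu\preceq\lambda$. The case $\mu=\lambda$ follows from (1).

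(6) By (2), Lemma 4.2 and induction on $l(w)$, each $\delta^\psi\star\Delta_w$ lies in the right hand side. ∎

## 5. Construction of the functor

### 5.1. Highest weight arrows

For dominant $\lambda$, we normalize $J_\lambda$ to be the top graded piece of $\mathsf Z(H^0(\lambda))$. Let $f_\lambda:\mathsf Z(H^0(\lambda))\to J_\lambda$ be the projection. Its fiber lies in $\mathrm{Wak}$. By Proposition 4.1, $f_\lambda$ and its convolutions with objects of $\mathrm{Wak}$ are therefore epimorphisms in $\mathrm{Wak}$.

The multiplication $H^0(\lambda)\otimes H^0(\mu)\to H^0(\lambda+\mu)$ is an isomorphism on highest weight spaces. So both $f_\lambda\star f_\mu$ and $f_{\lambda+\mu}\circ\mathsf Z(\mathrm{mult})$ have their fibers in $\langle J_\nu:\nu\prec\lambda+\mu\rangle$. By (2.3), there is a unique isomorphism $\kappa_{\lambda,\mu}:J_\lambda\star J_\mu\to J_{\lambda+\mu}$ with
$$\kappa_{\lambda,\mu}\circ(f_\lambda\star f_\mu)=f_{\lambda+\mu}\circ\mathsf Z(\mathrm{mult}).\tag{5.1}$$
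By uniqueness, the $\kappa_{\lambda,\mu}$ are associative. As in [CHS2, §5.2], the resulting monoidal functor $\lambda\mapsto J_\lambda$ extends to the group completion $X_*(T)$. This normalizes all $J_\lambda$.

**Proposition 5.1.** *There is a colimit-preserving $\mathcal T$-linear monoidal functor $F:\mathcal R_{\hat B}\to\mathcal H$ that extends $\mathsf Z$, with $F(\mathbf Z_\lambda)=J_\lambda$ and $F(\mathrm{ev}_\lambda)=f_\lambda$.*

*Proof.* Put $H=\hat G\times\hat T$. By (Z2), the rule $V\otimes\mathbf Z_\lambda\mapsto\mathsf Z(V)\star J_\lambda$ defines an exact monoidal functor $F:\mathrm{Rep}\,H\to\mathrm{Wak}$. Let $\tau_{E,E'}$ be the image of the symmetry of $E\otimes E'$. Consider the commutative algebra
$$A=\mathbf Z[\hat G/\hat U]=\bigoplus_{\lambda\text{ dominant}}H^0(\lambda)\otimes\mathbf Z_{-\lambda}.$$
By (5.1), the $f_\lambda$ define a map of algebras $f:F(A)\to\delta$.

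*Step 1: the $f_\lambda$ are compatible with symmetries.* We claim that
$$\tau_{\mathbf Z_\lambda,E}\circ(f_\lambda\star1)=(1\star f_\lambda)\circ\tau_{H^0(\lambda),E}$$
for all $E\in\mathrm{Rep}\,H$. The class of such $E$ is closed under sums, tensor products and inverses. It contains $\mathrm{Rep}\,\hat G$, because $\sigma_{V,Y}$ is natural in $Y$.

It remains to treat $E=\mathbf Z_\mu$ with $\mu$ dominant. Precompose both sides with the epimorphism $1\star f_\mu$, and postcompose with $\kappa_{\mu,\lambda}$. By (Z2) and (5.1), they become $f_{\lambda+\mu}\circ\mathsf Z(\mathrm{mult})$ and $f_{\lambda+\mu}\circ\mathsf Z(\mathrm{mult}\circ\mathrm{swap})$. These agree because $A$ is commutative.

*Step 2: extension to $A$-modules.* Send a free module $A\otimes E$ to $F(E)$. Send the $A$-linear extension of $\phi:E\to A\otimes E'$ to $(f\star1)\circ F(\phi)$. This is a functor since $f$ is multiplicative, and it is monoidal by Step 1.

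The free modules generate $\mathrm{Mod}_A(\mathrm{Ind}\,K^b\mathrm{Rep}\,H)$, and their mapping complexes are concentrated in degree $0$. Our functor therefore extends to a colimit-preserving $\mathbf Z$-linear monoidal functor from this category to $\mathcal H$. By exactness, it kills the modules induced from acyclic complexes. Thus it descends to
$$F:\mathcal M:=\mathrm{Mod}_A(\mathrm{Ind}\,D^b\mathrm{Rep}\,H)\to\mathcal H.$$

*Step 3: $\hat B$-modules as a quotient of $\mathcal M$.* Put $P=H^0(\zeta)\otimes\mathbf Z_{-\zeta}\subset A$. The line bundle attached to $\zeta$ on $\hat G/\hat B$ is ample and globally generated. So the non-vanishing locus of $P$ in $\operatorname{Spec}A$ is $\hat G/\hat U=H/\hat B$. Restriction to it is a functor $r:\mathcal M\to\mathrm{Ind}\,D^b\mathrm{Rep}\,\hat B$.

Let $\mathrm{Kos}$ be the Koszul complex of $A\otimes P\to A$. We claim that $r$ is the quotient by the localizing ideal generated by $\mathrm{Kos}$.

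Let $I$ be the fiber of $A\to\mathrm{Kos}$, and put $A'=\operatorname{colim}_n(I^\vee)^{\otimes_An}$. As $\mathrm{Kos}$ is an algebra, the map $\mathrm{Kos}\to\mathrm{Kos}\otimes_AI^\vee$ is zero, so $\mathrm{Kos}\otimes_AA'=0$. As $\mathrm{Kos}$ is self-dual up to an invertible object, the cofiber of $A\to A'$ lies in the ideal. Hence $A'\otimes_A-$ is the localization away from the ideal.

Since $r(\mathrm{Kos})=0$, we get a map $A'\to R\Gamma(\hat G/\hat U,\mathcal O)$. After forgetting the $H$-action it is an isomorphism, by the usual description of restriction to an open subset of an affine scheme. Both sides lie in degrees $\ge0$, where forgetting the action is conservative. So the map is an isomorphism.

By the projection formula, the functor induced by $r$ on the quotient is fully faithful. It is essentially surjective because the $\mathbf Z_\lambda$ generate the target. This proves the claim.

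*Step 4: $Y:=F(\mathrm{Kos})$ vanishes.* The multiplication $P\otimes\mathrm{Kos}\to\mathrm{Kos}$ is null-homotopic. Let $Y'$ be the fiber of $f:F(P)\to\delta$. Then $Y$ is a retract of $Y'\star Y[1]$, and hence of $(Y')^{\star n}\star Y[n]$ for all $n$.

Now $Y'\in\langle J_\nu:\nu\prec0\rangle$, and $Y$ involves only finitely many $J_\nu$. By (2.3), $\underline{\mathrm{Hom}}((Y')^{\star n}\star Y,Y)=0$ for $n\gg0$. So $Y=0$.

Thus $F$ factors through $r$, and we extend it $\mathcal T$-linearly. ∎

### 5.2. Integrality of the monodromy

If $L$ is a $\hat B$-equivariant Adams lattice, then $F(L^{\rm mot})\in\mathrm{Wak}$. By $\mathcal T$-linearity, $\beta F(L^{\rm mot})=\beta F(L)$, where on the right $L$ is just a $\hat B$-module.

**Proposition 5.2.** *There is a map of algebras $\epsilon:F(R)\to\delta$ with the following property. For $M\in\mathrm{Rep}\,\hat B$, with coaction $\mathrm{co}_M:M\to\mathbf Z[\hat U]\otimes M$, put*
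$$m_M=(\beta\epsilon\star1)\circ\beta F(\mathrm{co}_M).$$
*If $M=V$ is a representation of $\hat G$, then $m_M$ is the monodromy $m_V$.*

*Proof.* We first work rationally, as in [AB]. By (Z2), the symmetries between the objects $\mathsf Z(V)(n)$ are natural for all morphisms in $\mathrm{Wak}$. So these objects form a symmetric monoidal category.

By Peter–Weyl, the natural family $N_V$ is the same as a map $\mathsf Z(\mathbf Q[\hat G])(1)\to\delta_{\mathbf Q}$. The Leibniz rule (Z3) says that it factors through the cotangent space at the identity. We obtain $\epsilon_1:\mathsf Z(\hat{\mathfrak g}^*_{\mathbf Q})(1)\to\delta_{\mathbf Q}$, which recovers $N_V$ when composed with the coaction $V\to\hat{\mathfrak g}^*\otimes V$. It extends to a map of algebras
$$F(\operatorname{Sym}(\hat{\mathfrak g}^*_{\mathbf Q}(1)))\to\delta_{\mathbf Q}.$$

We have $f_\lambda\circ N_{H^0(\lambda)}=0$. Indeed, by (2.3) this map factors through a map $J_\lambda(1)_{\mathbf Q}\to(J_\lambda)_{\mathbf Q}$, and these vanish by (2.2). The functions $n\mapsto\mathrm{ev}_\lambda(nv)$, for dominant $\lambda$ and $v\in H^0(\lambda)$, span the annihilator $\hat{\mathfrak u}^\perp\subset\hat{\mathfrak g}^*_{\mathbf Q}$. So $\epsilon_1$ vanishes on $F(\hat{\mathfrak u}^\perp)(1)$. Hence our algebra map factors through $\epsilon:F(R)_{\mathbf Q}\to\delta_{\mathbf Q}$.

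In the coordinate $n=\log u$, the coaction $\mathrm{co}_V$ is $v\mapsto\sum_kn^kv/k!$. Therefore, by (2.4),
$$(\beta\epsilon\star1)\circ\beta F(\mathrm{co}_V)=\exp(\beta N_V)=m_V.$$

It remains to show that $\epsilon$ is integral. By Proposition 4.1 it suffices to do so for $\beta\epsilon$. Let $M_V\subset\mathbf Z[\hat U]$ be the image of the matrix coefficient map $V\otimes V^*\to\mathbf Z[\hat U]$. These submodules exhaust $\mathbf Z[\hat U]$, because $\hat U$ is closed in $\hat G$.

The pullback of $\beta\epsilon$ to $\beta F(V\otimes V^*)$ is the transpose of $m_V$, so it is integral. It vanishes on $\beta F$ of the kernel of $V\otimes V^*\to M_V$, since it does so rationally and Hom groups are torsion-free. So it descends to an integral map on $\beta F(M_V)$. Thus $\epsilon$ is integral. It is multiplicative, again by torsion-freeness. ∎

**Definition 5.3.** Regard $\delta$ as a right $F(R)$-module via $\epsilon$. We define
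$$\Phi:\mathcal S\to\mathrm{Whit}(\mathrm{Fl}),\qquad\Phi(X)=\delta^\psi\star\big(\delta\otimes_{F(R)}F(X)\big).$$

This functor preserves colimits and is $\mathcal R_{\hat B}$-linear: we have $\Phi(X\otimes M)=\Phi(X)\star F(M)$. In particular $\Phi(R\otimes M)=\delta^\psi\star F(M)$. The $R$-linear extension of $\phi:M\to R\otimes M'$ is sent to $\delta^\psi\star((\epsilon\star1)\circ F(\phi))$.

## 6. Simple reflections

Fix a simple root $\alpha$, with reflection $s$. Let $\hat P\supset\hat B$ be the corresponding parabolic, with unipotent radical $\hat U_\alpha$.

Put $V=H^0(\zeta)$. Its weights in $\zeta+\mathbf Z\alpha^\vee$ are $\zeta$ and $s\zeta=\zeta-\alpha^\vee$, each of multiplicity one. The other weight spaces form a $\hat P$-submodule $V'$. The quotient $M_\alpha=V/V'$ is the two-dimensional representation of the Levi factor with highest weight $\zeta$.

### 6.1. Commutation with $B_s$

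Put $x=s\,t(\zeta)$. Then $l(x)=l(t(\zeta))-1$, and
$$sx=t(\zeta),\qquad xs=t(s\zeta),\qquad sxs=t(\zeta)s.$$
These have lengths $l(x)+1$, $l(x)+1$ and $l(x)+2$. Put $D=\{x,sx,xs,sxs\}$.

**Lemma 6.1.**

1. *$J_\zeta\approx\nabla_s\star\nabla_x$ and $J_{s\zeta}\approx\nabla_x\star\Delta_s$.*
2. *$F(V')$ is supported on a closed union of orbits $\mathrm{Fl}^w$ with $w\notin D$.*

*Proof.* (1) The first formula is clear. The cocharacter $\mu=\zeta+s\zeta$ is dominant. We have $t(\mu)=x^2$ and $l(t(\mu))=2l(x)$. Hence $J_\mu\approx\nabla_x\star\nabla_x$, and $J_{s\zeta}\cong J_\mu\star J_\zeta^{-1}\approx\nabla_x\star\Delta_s$.

(2) By Lemma 4.2, it suffices to show that a weight $\mu$ of $V$ with $x\le t(\mu)$ lies in $\zeta+\mathbf Z\alpha^\vee$. We have $l(t(\mu))\le l(x)+1$, and $x$ is not a translation. So $t(\mu)=rx$ for an affine reflection $r$. The linear part of $r$ is $s$, so $r=t(k\alpha^\vee)s$ for some $k$. Thus $\mu=\zeta+k\alpha^\vee$. ∎

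**Proposition 6.2.** *For $M\in\mathrm{Rep}\,\hat P$ we have $\delta^\psi\star F(M)\star B_s=0$.*

*Proof.* The modules $M_\alpha^{\otimes n}\otimes\mathbf Z_\mu$ with $\langle\alpha,\mu\rangle=0$ generate $D^b\mathrm{Rep}\,\hat P$ as a thick subcategory. Indeed, filtering by weights modulo $\mathbf Z\alpha^\vee$ reduces this to the Levi factor. There it follows by induction on highest weights, since each dominant weight of the Levi factor is the highest weight, with multiplicity one, of one of these modules.

By Lemma 4.4(2), it is thus enough to show $F(M)\star B_s\cong B_s\star F(M)$ for $M=\mathbf Z_\mu$ and $M=M_\alpha$.

In the first case we may assume that $\mu$ is antidominant, so that $J_\mu\approx\Delta_{t(\mu)}$. We have $st(\mu)=t(\mu)s>t(\mu)$. Both $\Delta_{t(\mu)}\star B_s$ and $B_s\star\Delta_{t(\mu)}$ are the extension by zero of the shifted constant motive on $\mathrm{Fl}^{t(\mu)}\cup\mathrm{Fl}^{st(\mu)}$.

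In the second case, put $\mathcal A=\langle\nabla_w:w\in D\rangle$ and $\mathcal B=\langle\Delta_w:w\notin D\rangle$. There are no non-zero maps from $\mathcal B$ to $\mathcal A$. By (2.1), both are stable under left and right convolution with $B_s$. By Lemma 6.1, the sequence
$$F(V')\to\mathsf Z(V)\to F(M_\alpha)$$
has its first term in $\mathcal B$ and its last term in $\mathcal A$. Such decompositions are unique. So $\mathsf Z(V)\star B_s\cong B_s\star\mathsf Z(V)$ induces the required isomorphism. ∎

### 6.2. The simple root coordinate

Let $u_\alpha:\hat U\to\mathbf G_a$ be the simple root coordinate with kernel $\hat U_\alpha$. It has degree one and spans a $\hat B$-stable line of weight $\alpha^\vee$.

As in §3.2, $\mathbf Z[\hat U_\alpha]$ is a union of $\hat P$-stable Adams lattices. Put $R_\alpha=\mathbf Z[\hat U_\alpha]^{\rm mot}$. Multiplication by $u_\alpha$ is injective on $\operatorname{gr}\mathbf Z[\hat U]$, with cokernel $\operatorname{gr}\mathbf Z[\hat U_\alpha]$. We obtain a fiber sequence in $\mathcal S$,
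$$\mathcal O(\zeta)(1)\xrightarrow{\ u_\alpha\ }\mathcal O(s\zeta)\to R_\alpha\otimes\mathbf Z_{s\zeta}.\tag{6.1}$$
The functor $\Phi$ sends the first map to $\delta^\psi\star e$, where $e:J_\zeta(1)\to J_{s\zeta}$ is obtained by restricting $\epsilon$ to the line spanned by $u_\alpha$.

**Lemma 6.3.** *The morphism $e$ is not divisible by any prime.*

*Proof.* In a suitable basis, $u\in\hat U$ acts on $M_\alpha$ by $v_\zeta\mapsto v_\zeta+u_\alpha(u)v_{s\zeta}$. So $m_{M_\alpha}-1$ is the composite
$$\beta F(M_\alpha)\to\beta J_\zeta\xrightarrow{\ \beta e\ }\beta J_{s\zeta}\to\beta F(M_\alpha).$$
It suffices to show that this is non-zero modulo every prime $p$.

We work over $\mathbf C$. Let $L\subset G$ be the Levi subgroup with roots $\pm\alpha$. Let $\mathrm{CT}$ be hyperbolic localization for a cocharacter with centralizer $L$.

The orbit $\mathrm{Gr}_L^\zeta$ is a projective line. Its closure in Gaitsgory's degeneration for $L$ is a smooth surface, whose special fiber $C$ consists of two lines meeting transversally [Ga, §1.2.3]. The curve $C$ is the union of the Iwahori orbits of $L$ through $t(\zeta)$, $t(s\zeta)$ and $x$.

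Under the Satake equivalence, $\mathrm{CT}$ corresponds to restriction to $\hat L$, up to shifts. On the component of $\mathrm{Gr}_L$ containing $\mathrm{Gr}_L^\zeta$, it therefore sends the Satake sheaf of $V$ to a shift of the constant sheaf on $\mathrm{Gr}_L^\zeta$. By (Z4), $\mathrm{CT}(\beta\mathsf Z(V))|_C$ is a shift of the nearby cycles $\Psi(\mathbf Z)$ of the degenerating conic, compatibly with monodromy.

Hyperbolic localization does not enlarge closed $T$-stable supports. So $\mathrm{CT}(\beta F(V'))|_C=0$ by Lemma 6.1(2). It follows that $\mathrm{CT}(-)|_C$ takes $m_{M_\alpha}$ to the monodromy $m$ of $\Psi(\mathbf Z)$.

On the perverse sheaf $\Psi(\mathbf F_p)[1]$ we have $m-1=\mathrm{var}\circ\mathrm{can}$. As the surface is smooth, $\mathrm{can}$ is surjective and $\mathrm{var}$ is injective. The vanishing cycles at the node have rank one. So $m-1\ne0$. ∎

**Proposition 6.4.** *We have $\Phi(R_\alpha\otimes\mathbf Z_{s\zeta})\approx\delta^\psi\star\nabla_x\star B_s$.*

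*Proof.* By Lemma 6.1(1), left convolution with $\Delta_s$ turns $e$, up to twist, into a map
$$e':\nabla_x(n)\to\Delta_s\star\nabla_x\star\Delta_s$$
for some $n$. We compare it with $g=\iota\star1\star\iota:\nabla_x\to\Delta_s\star\nabla_x\star\Delta_s$.

By (2.1), the cofiber of $g$ is an iterated extension of two kinds of objects. The first are the $\nabla_x(-i)[-i]$ with $i\in\{1,2\}$. The second are twists and shifts of $\nabla_w$ with $w>x$, and these receive no maps from twists of $\nabla_x$. With (2.2), we see that the cofiber of
$$g:\mathbf Z\to\underline{\mathrm{Hom}}(\nabla_x,\Delta_s\star\nabla_x\star\Delta_s)$$
lies in $\mathcal T^+[-1]$.

By Lemmas 2.1 and 2.2, either $e'=0$, or $n=0$ and $e'$ is an integer multiple of $g$. Lemma 6.3 forces $e'=\pm g$.

By Lemma 4.4(2), $\delta^\psi\star\iota$ is an isomorphism. So the cofiber of $\delta^\psi\star e$ agrees, up to twist, with that of $\delta^\psi\star\nabla_x\star\iota$. The latter is $\delta^\psi\star\nabla_x\star B_s$, and we conclude by (6.1). ∎

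## 7. The equivalence

### 7.1. Proof of the main theorem

**Theorem 7.1.** *The functor $\Phi:\mathrm{IndCoh}(\hat U^{\rm mot}/\hat B)\to\mathrm{Whit}(\mathrm{Fl})$ is an equivalence.*

*Proof.* By Lemma 4.4(6), $\Phi$ sends the compact generators $\mathcal O(\lambda)(n)$ to compact generators. For compact $X$, put
$$Q(X,Y)=\operatorname{cofib}\big(\underline{\mathrm{Hom}}(X,Y)\to\underline{\mathrm{Hom}}(\Phi X,\Phi Y)\big).$$
This commutes with colimits in $Y$, and is unchanged if both arguments are tensored by the same $\mathbf Z_\nu$. We must show $Q(\mathcal O(\lambda),\mathcal O(\mu))=0$ for all $\lambda,\mu$. By Lemmas 3.5 and 4.4(5),
$$Q(\mathcal O(\lambda),\mathcal O(\mu))=0\quad\text{unless }\mu\prec\lambda.\tag{7.1}$$

Let $K$ be $\mathbf Z_{-\zeta}$, regarded as an $R$-module through the augmentation. There is a fiber sequence
$$\mathfrak m\otimes\mathbf Z_{-\zeta}\to\mathcal O(-\zeta)\to K.\tag{7.2}$$

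*Step 1: with $\alpha$ and $\hat P$ as in §6, we have $Q(R\otimes M,K)=0$ for $M\in\mathrm{Rep}\,\hat P$.*

We show that source and target both vanish. The source is $R\mathrm{Hom}_{\hat B}(M,\mathbf Z_{-\zeta})$. It vanishes because $\mathbf Z_{-\zeta}$ defines the line bundle $\mathcal O(-1)$ on $\hat P/\hat B=\mathbf P^1$.

For the target, let $\mathcal K\subset\mathcal S$ consist of those $Y$ for which $\underline{\mathrm{Hom}}(\delta^\psi\star F(M),\Phi Y)=0$ for all $M\in\mathrm{Rep}\,\hat P$. This is a localizing subcategory, stable under twists. By duality and the linearity of $\Phi$, it is stable under tensoring with $\hat P$-modules. Hence it is stable under tensoring with $R_\alpha$, which is built from Tate twists of $\hat P$-modules.

By Propositions 6.2 and 6.4 and Lemma 4.4(3), $\mathcal K$ contains $R_\alpha\otimes\mathbf Z_{s\zeta}$. Since $-\zeta-s\zeta$ is a character of $\hat P$, it contains all the modules $R_\alpha\otimes R_\alpha^{\otimes k}\otimes\mathbf Z_{-\zeta}$. These are the terms of the bar resolution of $K$ over $R_\alpha$. So $K\in\mathcal K$.

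*Step 2: $Q(\mathcal O(\lambda),K)=0$ for all $\lambda$.*

By (3.1) and (7.2), $K\in\langle\mathcal O(\mu):\mu\succeq-\zeta\rangle$. So (7.1) gives the claim unless $\lambda+\zeta\succ0$. In that case we induct on the height of $\lambda+\zeta$.

There is a simple root $\alpha$ with $\langle\alpha,\lambda+\zeta\rangle>0$, that is, with $n:=\langle\alpha,\lambda\rangle\ge0$. The $\hat P$-module $M_\alpha^{\otimes n}\otimes\mathbf Z_{\lambda-n\zeta}$ has the weight $\lambda$ with multiplicity one, and its other weights are $\prec\lambda$. Step 1 and the induction hypothesis give the claim.

*Step 3: $Q(\mathcal O(\lambda),\mathcal O(-\zeta))=0$ for all $\lambda$.*

Again (7.1) lets us assume $\lambda+\zeta\succ0$ and induct on the height. By Step 2 and (7.2), we may replace $\mathcal O(-\zeta)$ by $\mathfrak m\otimes\mathbf Z_{-\zeta}$. By (3.1), it then suffices to treat $\mathcal O(\nu-\zeta)$ for $\nu\succ0$. But
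$$Q(\mathcal O(\lambda),\mathcal O(\nu-\zeta))=Q(\mathcal O(\lambda-\nu),\mathcal O(-\zeta)),$$
which vanishes by induction. ∎

### 7.2. Base change and realizations

Definition 4.3 makes sense over any base $S$ as in [CHS2], that is, a connected scheme smooth of finite type over a field or a Dedekind ring. It also makes sense for Betti sheaves. The reduced category is $\mathrm{Whit}_{\rm r}(\mathrm{Fl})=\mathrm{Whit}(\mathrm{Fl})\otimes_{\mathcal T}D(\mathrm{Ab}^{\mathbf Z})$.

**Corollary 7.2.** *There are equivalences*
$$\begin{aligned}\mathrm{Whit}(\mathrm{Fl}_S)&\cong\mathrm{IndCoh}(\hat U^{\rm mot}/\hat B)\otimes_{\mathcal T}\mathrm{DTM}(S),\\ \mathrm{Whit}(\mathrm{Fl}(\mathbf C),\mathbf Z)&\cong\mathrm{Ind}\,D^b\mathrm{Coh}(\hat U/\hat B),\\ \mathrm{Whit}_{\rm r}(\mathrm{Fl})&\cong\mathrm{Ind}\,D^b\mathrm{Coh}(\hat{\mathfrak u}/\hat B\times\mathbf G_m).\end{aligned}$$

*Proof.* Pullback to $S$ and Betti realization preserve $\delta^\psi$, the $\Delta_w$ and convolution. Hence they preserve the $\nabla_w\approx\Delta_{w^{-1}}^{-1}$. Lemma 4.4 holds in these settings with the same proof. Its part (4) shows that the left hand sides are the base changes of $\mathrm{Whit}(\mathrm{Fl})$.

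On the dual side, $R$ realizes to $\mathbf Z[\hat U]$ and reduces to $\operatorname{Sym}(\hat{\mathfrak u}^*(1))$. It remains to see that line bundles generate the coherent derived categories. Both rings are regular, so equivariant coherent sheaves have finite resolutions by equivariant vector bundles. By the graded Nakayama lemma, a lowest weight space of such a bundle generates a subbundle that is a sum of line bundles. We conclude by induction on the rank. ∎

**Remark 7.3.** Let $G$ be any split reductive group. Let $\mathbf G_m$ act on $\mathrm{Fl}$ through the adjoint torus, and let $\mathrm{Whit}(\mathrm{Fl})$ be generated by the standard objects described after Definition 4.3. The group $G'=(G_{\rm sc}\times T_{\rm sc})/Z(G_{\rm sc})$ satisfies Assumption 2.3, and $\pi_1(G')$ surjects onto $\pi_1(G_{\rm ad})$.

Each component of $\mathrm{Fl}_G$ or $\mathrm{Fl}_{G'}$ maps onto a component of $\mathrm{Fl}_{G_{\rm ad}}$ by an ind-proper map that is an isomorphism on Iwahori orbits. By proper base change and localization, such a map induces an equivalence on motives, and it matches the standard objects. So $\mathrm{Whit}(\mathrm{Fl}_G)$ is a sum of blocks indexed by $\pi_1(G)$, each depending only on the image of its index in $\pi_1(G_{\rm ad})$.

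The same is true for $\mathcal S$, decomposed according to the characters of the center of $\hat G$. Thus Theorem 7.1 for $G'$ gives a $\mathcal T$-linear equivalence for $G$. This completes the proof of Theorem 1.2.

## 8. Comparison with reduced motives

Recall the functor $D(\mathrm{Ab}^{\mathbf Z})\to\mathcal T$ that turns the grading into the Tate twist. We call a $\mathcal T$-linear category *split* if it is $\mathcal T$-linearly equivalent to $\mathcal D\otimes_{D(\mathrm{Ab}^{\mathbf Z})}\mathcal T$ for some presentable $D(\mathrm{Ab}^{\mathbf Z})$-linear category $\mathcal D$.

**Theorem 8.1.** *For a subring $\Lambda\subset\mathbf Q$, the following are equivalent.*

1. *All primes $p<h$ are invertible in $\Lambda$.*
2. *With $\Lambda$-coefficients, $\mathrm{Whit}(\mathrm{Fl})$ is $\mathcal T$-linearly equivalent to (1.2).*
3. *$\mathrm{Whit}(\mathrm{Fl})\otimes\Lambda$ is split.*

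*If these conditions fail, then neither $\mathcal H\otimes\Lambda$ nor $\mathrm{DTM}(\mathrm{Fl})\otimes\Lambda$ is split.*

*Proof.* (1)⇒(2). The algebra $\mathbf Z[\hat U]$ is generated by its weight spaces whose weights are positive coroots. These only involve the degrees $1,\dots,h-1$. For $p\ge h$, the corresponding characters of $\mu_{p-1}\subset\mathbf Z_p^\times$ are distinct. So these weight spaces become graded after tensoring with $\mathbf Z_p$.

Hence $\Lambda[\hat U]$ is a graded subalgebra of $\mathbf Q[\hat U]$, and so it coincides with its associated graded. By Corollary 3.3, $R\otimes\Lambda\cong\operatorname{Sym}(\hat{\mathfrak u}^*(1))\otimes\Lambda$ as algebras in $\mathcal R_{\hat B}$. Now apply Theorem 1.2.

(2)⇒(3) is clear.

(3)⇒(1). Suppose that a prime $p<h$ is not invertible in $\Lambda$. Let $\beta_p:\mathcal T\to D(\mathbf F_p)$ be the mod $p$ Betti realization, identified with the étale realization over $\overline{\mathbf Q}$. Choose $\gamma\in\mathrm{Gal}_{\mathbf Q}$ with $\chi(\gamma)=1+p$ in $\mathbf Z_p^\times$.

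The element $\gamma$ is a symmetric monoidal automorphism of $\beta_p$. It is trivial on $D(\mathrm{Ab}^{\mathbf Z})$, as one checks on the ordinary category of graded free modules.

For a $\mathcal T$-linear category $\mathcal C$, it induces an autoequivalence $\gamma_*$ of $\mathcal C\otimes_{\mathcal T}D(\mathbf F_p)$. For compact $X\in\mathcal C$, this autoequivalence fixes the image $X_p$ of $X$. It acts on
$$\mathrm{End}(X_p)=H^0\beta_p\underline{\mathrm{End}}(X)$$
through $\gamma$. If $\mathcal C\otimes\Lambda$ is split, then $\gamma_*$ is isomorphic to the identity. In that case $\gamma$ acts on $\mathrm{End}(X_p)$ by an inner automorphism.

Take $\mathcal C=\mathcal S$ and $X=R\otimes V$, where $V$ is a faithful representation of the adjoint group of $\hat G$. Then
$$\mathrm{End}(X_p)=(\mathbf F_p[\hat U]\otimes\mathrm{End}\,V)^{\hat B}$$
contains the tautological element $\mathbf u$. It is central, because the value of an equivariant function at $u$ commutes with $u$. Moreover, $\gamma$ acts by $\Psi^{1+p}$, so it sends $\mathbf u$ to $\mathbf u^{1+p}$.

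If $\gamma$ were inner, we would get $\mathbf u^p=1$. But the order of a regular unipotent element in characteristic $p$ is the least power of $p$ that is $\ge h$ [Te, 0.4]. This exceeds $p$, a contradiction.

For the last claim, take $X=\mathsf Z(V)$ in $\mathcal H$. Convolution with $\delta^\psi$ and Theorem 7.1 give a $\gamma$-equivariant ring map
$$\mathrm{End}(\mathsf Z(V)_p)\to\mathrm{End}((R\otimes V)_p).$$
By Proposition 5.2 it sends $m_V$ to $\mathbf u$. If $\gamma$ were inner on the source, then $\mathbf u^{1+p}$ would be conjugate to $\mathbf u$, and hence equal to it. We have just excluded this.

The same argument applies to $\mathrm{DTM}(\mathrm{Fl})$, since forgetting $\mathcal I$-equivariance does not change the endomorphisms of the perverse sheaf $\mathsf Z(V)_p$. Finally, all objects used here lie in the neutral block. So, as in Remark 7.3, the statements about $\mathrm{Whit}(\mathrm{Fl})$ and $\mathrm{DTM}(\mathrm{Fl})$ do not require Assumption 2.3. ∎
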